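\documentclass[a4paper,11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{a4wide}
\usepackage[leqno]{amsmath}
\usepackage{amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem*{rem}{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbf{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\Db}{\bar D_t}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\sfp}{\mathsf{p}}
\newcommand{\sfu}{\mathsf{u}}
\newcommand{\sfH}{\mathsf{H}}
\newcommand{\sfY}{\mathsf{Y}}
\newcommand{\bn}{\mathbf{n}}
\newcommand{\nm}[1]{\left\Vert#1\right\Vert}
\DeclareMathOperator{\dive}{div}
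\DeclareMathOperator{\tr}{tr}

\title{Blow-up conditions for gravity water-waves\\ on the velocity alone and on the surface alone}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove two blow-up conditions for gravity water-waves, in any dimension and over an arbitrary bottom. While the depth and the Taylor coefficient stay bounded from below, a solution persists if the Lipschitz norm of the velocity at the surface is integrable in time, with no condition on the surface. It also persists if the surface is bounded in $C^{1+\eps}$ and integrable in time in $C^{3/2}$, with no condition on the velocity. In infinite depth the two lower bounds are not needed, so a singularity forces the slope or the curvature to be unbounded. The proofs rest on an energy estimate inside the fluid, with the pressure as a weight.
\end{abstract}

\section{Introduction}

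This paper identifies quantities that must become infinite when a gravity water-wave develops a singularity. The criteria known for large solutions require the joint control of the velocity and of the free surface. We show that each of the two suffices without the other.

The setting is that of \cite{ABZ,dP}. Let $d\geq1$ and let $\mathcal O\subset\R^d\times\R$ be a fixed, simply connected container. At time $t$ the fluid fills
\[
\Omega(t)=\{(x,y)\in\mathcal O;\ y<\eta(t,x)\}.
\]
It is bounded by the free surface $\Sigma(t)=\{y=\eta(t,x)\}$ and by the bottom $\Gamma$, on which no regularity is imposed. The depth $h(t)$ is the largest $h$ such that $\{\eta-h<y<\eta\}\subset\Omega(t)$. In infinite depth, $\Gamma=\emptyset$ and $h=\infty$.

The flow is incompressible and irrotational, and there is no surface tension. The velocity $v=\nabla_{x,y}\phi$ and the pressure $P$ then satisfy
\begin{equation}\label{eq:ww}
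\left\{
\begin{aligned}
&\Delta_{x,y}\phi=0,\qquad \partial_t\phi+\tfrac12|v|^2+gy=-P&&\text{in }\Omega(t),\\
&\partial_t\eta=\partial_y\phi-\nabla\eta\cdot\nabla_x\phi,\qquad P=0&&\text{on }\Sigma(t),\\
&\partial_n\phi=0&&\text{on }\Gamma,
\end{aligned}\right.
\end{equation}
where $g>0$ and the last condition is meant in the variational sense. The solution is determined by $\eta$ and $\psi=\phi|_{y=\eta}$, and the energy $\int_\Omega|v|^2+g\int\eta^2$ is conserved. We use the following functions of $(t,x)$:
\[
V=\nabla_x\phi|_{y=\eta},\qquad B=\partial_y\phi|_{y=\eta},\qquad a=-\partial_yP|_{y=\eta}.
\]
The last one is the Taylor coefficient, and we put $c(t)=\inf_xa(t,x)$.

The Cauchy problem for large data was solved by Wu \cite{Wu1,Wu2} in infinite depth and by Lannes \cite{La} in finite depth. We work with the solutions of Alazard, Burq and Zuily.

\begin{thm}[\cite{ABZ}]\label{thm:ABZ}
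Let $d\geq1$ and $s>1+d/2$. Take data with $\eta_0,\psi_0\in H^{s+\frac12}(\R^d)$, $V_0,B_0\in H^s(\R^d)$, $h(0)>0$ and $c(0)>0$. On some time interval, \eqref{eq:ww} has a unique solution such that $(\eta,\psi,V,B)$ is continuous with values in these spaces and $h$, $c$ have positive lower bounds.
\end{thm}

From now on $[0,T)$ is the maximal interval of existence of such a solution.

Craig and Wayne \cite{CW} asked how solutions break down, and in particular whether breakdown can be attributed to a divergence of the curvature. The estimates of Christodoulou and Lindblad \cite{CL} propagate regularity while the curvature and the gradient of the velocity are both bounded. In infinite depth, Wang and Zhang \cite{WZ} continued the solution when $1/c$ is bounded, the mean curvature is bounded in $L^2\cap L^p$ with $p>2d$, and $\nabla(V,B)\in L^6_tL^\infty_x$. Related criteria allowing vorticity are in \cite{WZZZ,Gi}. De Poyferr\'e proved three criteria which need less regularity of the surface and allow any bottom. Here is the first one.

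\begin{thm}[{\cite[Theorem 1.2]{dP}}]\label{thm:dP}
Let $\eps>0$. If $T<\infty$, the following two statements cannot both hold.
\begin{itemize}
\item The functions $1/h$, $1/c$, $\nm{\eta}_{W^{1+\eps,\infty}}$, $\nm{(V,B)}_{W^{\eps,\infty}}$ and $\nm{a}_{W^{\eps,\infty}}$ are bounded on $[0,T)$.
\item The functions $\nm{\partial_ta+V\cdot\nabla a}_{L^\infty}$, $\nm{a}_{W^{1/2,\infty}}$, $\nm{\nabla\eta}^3_{W^{1/2,\infty}}$ and $\nm{(V,B)}^3_{W^{1+\eps,\infty}}$ are integrable on $[0,T)$.
\end{itemize}
\end{thm}

His other two criteria lower the exponent $3$ to $1$, at the price of a bound on a Sobolev norm. The sharpest pointwise criterion that we know for large solutions in every dimension is due to Ifrim, Pineau, Tataru and Taylor \cite{IPTT}. It concerns a bounded drop, possibly with vorticity. Apart from the Taylor condition and the absence of self-intersection, it requires
\begin{equation}\label{eq:IPTT}
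\sup_{t<T}\big(\nm{v}_{C^{1/2+\eps}}+\nm{\Sigma}_{C^{1+\eps}}\big)+\int_0^T\big(\nm{v}_{W^{1,\infty}}+\nm{\Sigma}_{C^{3/2}}\big)\dd t<\infty .
\end{equation}

Our first result retains only the integral of the Lipschitz norm of the velocity.

\begin{thm}\label{thm:vel}
Let $d\geq1$ and $s>1+d/2$, and consider a solution given by Theorem~\ref{thm:ABZ}. If $T<\infty$, then at least one of the following is infinite:
\begin{itemize}
\item $\sup_{0\leq t<T}1/h(t)$,
\item $\sup_{0\leq t<T}1/c(t)$,
\item $\int_0^T\nm{\nabla(V,B)(t)}_{L^\infty(\R^d)}\dd t$.
\end{itemize}
If the depth is infinite or the bottom is flat, then $T<\infty$ implies that the integral is infinite.
\end{thm}

The second result retains only the conditions on the surface.

\begin{thm}\label{thm:surf}
Let $d\geq1$, $s>1+d/2$ and $\eps>0$, and consider a solution given by Theorem~\ref{thm:ABZ}. If $T<\infty$, then at least one of the following is infinite:
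\begin{itemize}
\item $\sup_{0\leq t<T}1/h(t)$,
\item $\sup_{0\leq t<T}1/c(t)$,
\item $\sup_{0\leq t<T}\nm{\nabla\eta(t)}_{W^{\eps,\infty}(\R^d)}$,
\item $\int_0^T\nm{\nabla\eta(t)}_{W^{1/2,\infty}(\R^d)}\dd t$.
\end{itemize}
The second quantity can be omitted if the bottom is flat, and the first two if the depth is infinite.
\end{thm}

This answers the question of Craig and Wayne for surfaces that are graphs. Let $\varkappa=\dive\big(\nabla\eta/\sqrt{1+|\nabla\eta|^2}\big)$ be the mean curvature.

\begin{cor}\label{cor:curv}
In infinite depth, if $T<\infty$, then $\nm{\nabla\eta(t)}_{L^\infty}+\nm{\varkappa(t)}_{L^p}$ is unbounded on $[0,T)$ for every $p\in[2d,\infty]$.
\end{cor}

\begin{rem}
\begin{itemize}
\item Each of Theorems~\ref{thm:vel} and~\ref{thm:surf} contains the three criteria of \cite{dP} and the criterion of \cite{WZ}. To our knowledge both are new even for $d=1$.
\item The integral in Theorem~\ref{thm:vel} is invariant under the scaling of the equations, and it is finite if the solution extends past $T$. In infinite depth it therefore characterizes the lifespan. The gradient is taken in $x$, so it also detects the overturning waves of \cite{CCFGL}.
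\item Unlike \eqref{eq:IPTT}, our results do not allow vorticity. They are not comparable with the criteria for $d=1$ that use BMO norms \cite{HIT}, use square-integrable norms at small steepness \cite{AIT}, or allow angled crests \cite{Wu3,Ag}. Those criteria involve both unknowns. For $d\geq2$, data that are small in a critical norm are treated in \cite{IPT}.
\end{itemize}
\end{rem}

The difficulty in Theorem~\ref{thm:vel} is that its hypothesis gives no H\"older bound on $\nabla\eta$ and no upper bound on $a$. The constants in the usual elliptic and paradifferential estimates are therefore not under control. We work instead inside the fluid. We first show that $P$ is close to a linear function at every small scale, with a slope that may vary with the scale. This is enough for an energy weighted by powers of $P$. The growth of this energy is governed by $\nabla v$, by $D_tP/P$ and by a weighted norm of $\nabla^2P$. Since $\nabla^2P$ is essentially the material derivative of $-\nabla v$, interpolation in time bounds either of these two by time averages of the other. This costs one logarithm of the energy, which can be absorbed.

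Several ingredients come from earlier work. The absorption of a logarithm is that of \cite{BKM}, used for $D_tP$ in \cite{IPTT}. The use of $P$ as a defining function and of tangential projections goes back to \cite{CL}. Weights vanishing on the free boundary are standard for gases in a physical vacuum \cite{IT}. Dividing by a solution that vanishes on the boundary is the idea behind higher order boundary Harnack inequalities \cite{DS}. Our compactness arguments follow the method of \cite{Si}, and uniformly local norms were used for water-waves in \cite{ABZul}. Theorem~\ref{thm:dP} serves in the last step, to return from H\"older norms to $H^s$.

Section~\ref{sec:ell} collects elliptic estimates, and Section~\ref{sec:flat} proves the flatness of the pressure. Section~\ref{sec:control} estimates the quantities that govern the energy, which is studied in Section~\ref{sec:energy}. The theorems are proved in Section~\ref{sec:proof}. Appendix~\ref{app} contains three elementary lemmas.

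\section{Elliptic regularity}\label{sec:ell}

In Sections~\ref{sec:ell} to~\ref{sec:energy} we make the following assumption. It will be checked in Section~\ref{sec:proof} under the hypotheses of each theorem.
\begin{itemize}
\item[(H)] $T<\infty$. For all $t<T$ we have $h(t)\geq4h_0$ and $|\nabla\eta|\leq L$, where $0<h_0\leq1$. Moreover $\nabla\eta(t,\cdot)$ has a modulus of continuity independent of $t$.
\end{itemize}
Constants denoted by $C$ depend only on $d$, $L$ and the exponents involved. Constants denoted by $K$ may depend on the solution, but never on $t\in[0,T)$ or on the point. A subscript, as in $K_\sigma$, indicates an additional dependence.

\subsection{Notation and qualitative regularity}

We write $X=(x,y)$. On functions defined in the fluid, $\nabla$ and $\Delta$ act on $X$. Put
\[
\rho=\eta(t,x)-y,\qquad S_r=\{0<\rho<r\},\qquad D_t=\partial_t+v\cdot\nabla,
\]
\[
A=\nabla v,\qquad w=D_tP,\qquad N(t)=1+\sup_{S_{3h_0}}|A|.
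\]
The matrix $A$ is symmetric, trace-free and harmonic. From $D_tv=-\nabla P-ge_y$ we get
\begin{equation}\label{eq:basic}
D_tA=-\nabla^2P-A^2,\qquad\Delta P=-|A|^2,\qquad\Delta w=4A:\nabla^2P+2\tr A^3 .
\end{equation}
We also use $\Db=\partial_t+(V,B)(t,x)\cdot\nabla$, whose integral curves we call \emph{tracks}. The function $\rho$ is constant on tracks, and
\begin{equation}\label{eq:track}
|\Db f-D_tf|\leq|\nabla f|\int_0^\rho|A|,
\end{equation}
where the integral is over the vertical segment joining the point to $\Sigma$. On the surface,
\begin{equation}\label{eq:surf}
\Db\eta=B,\qquad\Db B=a-g,\qquad\Db\partial_i\eta=\partial_iB-\partial_iV\cdot\nabla\eta .
\end{equation}

Let $B_X$ be the ball with center $X$ and radius $\rho/(10+10L)$. We use the interior estimates for \eqref{eq:basic} on these balls without further comment. They show that bounds on $A$, $P$ and $w$ can be differentiated, each derivative costing a factor $1/\rho$. For instance, conservation of energy gives
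\begin{equation}\label{eq:energy0}
|\eta|\leq K,\qquad|\nabla^iv|\leq K\rho^{-i-\frac{d+1}2}\quad\text{in }S_{3h_0}.
\end{equation}

The next lemma has no uniformity as $t\to T$. It only ensures that the quantities we estimate are finite.

\begin{lem}\label{lem:qual}
On compact subintervals of $[0,T)$, the function $v$ is bounded in $H^{s+\frac12}(S_{3h_0})$, and $P+gy$ and $w$ are bounded in $H^{s+1}(S_{3h_0})$. Moreover $w=0$ on $\Sigma$, and $w/P$ is bounded in $H^s(S_r)$ for some $r>0$. In particular $A$ is bounded, and $\nabla P$, $\nabla w$, $w/P$ are bounded in $C^{1/2}$ near $\Sigma$.
\end{lem}

\begin{proof}
A strip under $\Sigma$ is the image of a flat strip by a diffeomorphism of class $H^{s+1}$, so the usual elliptic regularity applies (see \cite{ABZ,IPTT}). Namely, if $1\leq\sigma\leq s+1$, $f\in H^1$, $\Delta f\in H^{\sigma-2}$ and $f|_\Sigma\in H^{\sigma-1/2}$, then $f\in H^\sigma$ in any thinner strip. We apply this to $\phi$, then to $v$, then to $P+gy$, noting that $H^{s-1/2}$ is an algebra in dimension $d+1$.

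By \cite{ABZ,ABZZ}, $-\partial_t\phi$ is the variational harmonic extension of $g\eta+\frac12(|V|^2+B^2)$. Pull this problem back by the flow of $v$, cut off away from the bottom. Its coefficients and its boundary value are then $C^1$ in time, with values in $L^\infty$ and $H^{1/2}$. Hence $\partial_t^2\phi$ exists, and $w$ is $H^1$ near $\Sigma$ with zero trace. Since $\Delta w\in H^{s-1}$, we get $w\in H^{s+1}$. Finally $P$ and $w$ vanish on $\Sigma$ and $a\geq c(t)>0$, so Hardy's inequality in the flat strip gives $w/P\in H^s$.
\end{proof}

\subsection{Maximum principles}

Let $X_n\in\Omega(t_n)$ be points at depth $\rho_n\to0$. To \emph{blow up at $X_n$} is to move the surface point above $X_n$ to the origin, to dilate by $1/\rho_n$, and to pass to a subsequence. By (H), the rescaled functions $\rho$ converge in $C^1_{\rm loc}$ to a linear function $\ell$, and the domains converge to $\{\ell>0\}$. Odd reflection gives the following Liouville theorem.
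\begin{itemize}
\item[(L)] A harmonic function in $\{\ell>0\}$ that vanishes continuously on the boundary and is $o(|X|^2)$ at infinity is a multiple of $\ell$.
\end{itemize}
For two points $X$, $X'$ at depths $\rho$, $\rho'$, put
\[
\cD(X,X')=\frac{(\rho+\rho'+|x-x'|)^2}{\rho\rho'} .
\]
Then $\cD(X,X'')\leq\cD(X,X')\cD(X',X'')$.

\begin{lem}\label{lem:max}
Let $0\leq\kappa<\min(\beta,1-\beta)$ and $K_0\geq1$. There are $K$ and $r_1>0$ with the following property. Let $\omega>0$ satisfy $\omega(X')\leq K_0(\rho'/\rho)^\beta\cD(X,X')^\kappa\omega(X)$ in $S_{h_0}$, and let $f\in C^2(S_{h_0})$ be such that $f/\omega$ is bounded. Then
\[
\sup_{S_{h_0}}\frac{|f|}\omega\leq K\sup_{S_{h_0}}\frac{\rho^2|\Delta f|}\omega+2\sup_{S_{h_0}\setminus S_{r_1}}\frac{|f|}\omega .
\]
\end{lem}

\begin{proof}
Otherwise there are $t_n,f_n,\omega_n$ with $\sup|f_n|/\omega_n=1$, with $\rho^2|\Delta f_n|\leq\omega_n/n$, and with $|f_n|<\omega_n/2$ for $\rho\geq1/n$. Choose $X_n$ where $|f_n|\geq\omega_n/2$, and blow up $f_n/\omega_n(X_n)$ at $X_n$. The limit is harmonic, nonzero, and bounded by $K_0\ell^{\beta-\kappa}(1+\ell+|x|)^{2\kappa}$. It vanishes on the boundary and grows sublinearly, which contradicts (L).
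\end{proof}

We also use the maximum principle for variational solutions \cite[Proposition 2.7]{dP}: under a Lipschitz surface and over any bottom, the variational harmonic extension of a bounded function $f\in H^{1/2}$ is bounded by $\nm f_{L^\infty}$.

Finally we need a Schauder estimate. For $0<\gamma<1$,
\begin{equation}\label{eq:schauder}
\nm{\nabla P}_{C^\gamma(S_{2h_0})}+\sup_{S_{2h_0}}\rho^{1-\gamma}|\nabla^2P|\leq K\sup_{S_{3h_0}}\big(|P|+\rho^{1-\gamma}|A|^2\big),
\end{equation}
where $K$ depends only on $d$, $\gamma$, $h_0$ and $\nm{\nabla\eta}_{C^\gamma}$. Indeed, if $|A|^2\leq\rho^{\gamma-1}$, then locally $|A|^2=\partial_yf$ with $|\nabla f|\leq K\rho^{\gamma-1}$. So $f\in C^\gamma$, and \cite[Corollary 8.36]{GT} applies.

\subsection{Applications}

\begin{lem}\label{lem:rough}
Let $\beta\in(\frac13,\frac23)$ with $\beta\neq\frac12$. If $\beta>\frac12$, assume that $\nm{\nabla\eta}_{C^{2\beta-1}}\leq K$. Suppose that at some time $|A|\leq M\rho^{\beta-1}$ in $S_{3h_0}$, with $M\geq1$. Then in $S_{2h_0}$,
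\[
|v|\leq KM,\qquad|\nabla^2P|\leq KM^2\rho^{2\beta-2},\qquad|w|\leq K_M\rho^{3\beta-1}.
\]
Moreover $|P|\leq KM^2\rho^{2\beta}$ if $\beta<\frac12$, and $\nm{\nabla P}_{C^{2\beta-1}}\leq KM^2$ if $\beta>\frac12$.
\end{lem}

\begin{proof}
Vertical integration and \eqref{eq:energy0} give $|v|\leq KM$ in $S_{3h_0}$. The maximum principle gives $|\partial_t\phi|\leq KM^2$, hence $|P|\leq KM^2$ there. The estimates on $P$ follow from Lemma~\ref{lem:max} with $\omega=\rho^{2\beta}$ if $\beta<\frac12$, and from \eqref{eq:schauder} if $\beta>\frac12$.

We turn to $w$. By \eqref{eq:ww},
\[
w+\partial_t^2\phi=2v\cdot\nabla P+gv_y+v\cdot Av,
\]
and the right side is bounded by $K_{M,r}$ for $r\leq\rho\leq2h_0$. Fix $t$ and $r$. At times close to $t$, the potential $\phi$ is a variational solution in the fixed domain $\Omega(t)\cap\{\rho>r\}$, and so are its difference quotients in time. Hence $|\partial_t^2\phi|$ is bounded in this domain by its supremum on $\{\rho=r\}$. Put $J=\sup_{S_{h_0}}\rho^{1-3\beta}|w|$. We have shown that
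\[
\sup_{r\leq\rho\leq2h_0}|w|\leq Jr^{3\beta-1}+K_{M,r}.
\]
Since $|\Delta w|\leq K_M\rho^{3\beta-3}$, Lemma~\ref{lem:max} gives $J\leq K_{M,r}+2(r/r_1)^{3\beta-1}J$ for $r\leq r_1$. It remains to take $r$ small.
\end{proof}

\begin{lem}\label{lem:lower}
If the depth is infinite or the bottom is flat, then for every $\kappa>0$ we have $P\geq\rho^{1+\kappa}/K_\kappa$ in $S_{h_0}$.
\end{lem}

\begin{proof}
The function $P+gy=-\partial_t\phi-\frac12|v|^2$ is bounded and superharmonic, after an even reflection if there is a bottom. Hence $P\geq g(\inf\eta-y)$. In the region between $\Sigma$ and the plane $\{y=\inf\eta-2h_0\}$, it follows that $P$ lies above the bounded harmonic function with boundary values $0$ and $2gh_0$. Since $\eta$ is bounded, Harnack's inequality gives $P\geq1/K_r$ for $r\leq\rho\leq h_0$.

Let $f_r$ be the bounded harmonic function in $S_r$ equal to $0$ on $\Sigma$ and to $1$ on $\{\rho=r\}$. Blowing up shows that $f_r-\rho/r\to0$ as $r\to0$, uniformly in $t$ and $X$. Since $P\geq f_r\inf_{\rho=r}P$, we get
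\[
\inf_{r/2\leq\rho\leq r}P\geq2^{-1-\kappa}\inf_{\rho=r}P
\]
for all small $r$. Iterating proves the lemma.
\end{proof}

\section{Flatness of the pressure}\label{sec:flat}

Where $P>0$, we put
\[
\tau=\frac{\rho}{\sqrt P},\qquad u=\frac wP .
\]
Up to a constant, $\tau$ is the period of a wave of length $\rho$ when the gravity is $P/\rho$.

\begin{defn}
The pressure is \emph{uniformly flat} if $|v|+|P|+|w|\leq K$ in $S_{2h_0}$ and if, for every $\delta>0$, there is $r>0$ such that for all $t<T$ we have in $S_r$
\begin{equation}\label{eq:flat}
P\geq\rho^{3/2},\qquad\rho\Big|\nabla\log\frac P\rho\Big|+\tau^2|\nabla^2P|+\tau|u|\leq\delta .
\end{equation}
\end{defn}

In this section we assume, in addition to (H):
\begin{itemize}
\item[(T)] Either $c_*:=\inf_{t<T}c(t)>0$, or the depth is infinite, or the bottom is flat.
\end{itemize}

\subsection{From the velocity}

\begin{prop}\label{prop:flatvel}
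If $N\in L^1(0,T)$, then the pressure is uniformly flat.
\end{prop}

\begin{proof}
\emph{Step 1: rough bounds.} Let $\beta=9/20$ and
\begin{equation}\label{eq:M}
M(t)=1+\sup_{t'\leq t}\ \sup_{S_{3h_0}(t')}\rho^{1-\beta}|A| .
\end{equation}
By Lemma~\ref{lem:rough}, \eqref{eq:basic} and \eqref{eq:track}, we have $|\Db A|\leq KM(t)^2\rho^{2\beta-2}$ in $S_{h_0}$ up to time $t$. Let $t\geq T/2$ and $\sigma=\epsilon\rho^{1-\beta}/M(t)$ with $\epsilon$ small. Comparing $A$ with its mean over $[t-\sigma,t]$ on a track gives
\[
\rho^{1-\beta}|A|\leq M(t)\Big(\frac1\epsilon\int_{t-\sigma}^tN+K\epsilon\Big).
\]
We choose $\epsilon$, and then $r$, so that the bracket is at most $1/2$ for $\rho\leq r$. For $\rho\geq r$ we use \eqref{eq:energy0}. Thus $M\leq K+M/2$, and $M$ is bounded. By Lemma~\ref{lem:rough}, the functions $v$, $P$, $w$ are bounded, and
\[
\mu:=\frac{|P|}\rho+\rho|A|^2+\rho^{1/20}\leq K\rho^{-1/10}.
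\]

\emph{Step 2: choice of a point.} Label the tracks by $(\xi,\rho)$, where $\xi$ is the horizontal position at time $0$. Since $|\nabla V|\leq CN$, the maps $\xi\mapsto x$ are bi-Lipschitz, uniformly in $t$.

Suppose that for some $\delta$, \eqref{eq:flat} fails at points $(t_n,\xi_n,\rho_n)$ with $\rho_n\to0$. On compact time intervals \eqref{eq:flat} holds for small $\rho$, by Lemma~\ref{lem:qual} and the positivity of $a$. So $t_n\to T$. For $t\leq t_n$ and $\rho<h_0$, define
\[
\lambda=\rho_n+\rho+|\xi-\xi_n|+\mu\,(t_n-t)^2,\qquad\Theta=\mu\Big(\frac{\rho_n\rho}{\lambda^2}\Big)^{1/10}.
\]
For each $n$ the function $\Theta$ is bounded, and $\Theta(t_n,\xi_n,\rho_n)\geq\rho_n^{1/20}/2$. Choose $(t',\xi',\rho')$ where $\Theta\geq(1-1/n)\sup\Theta$. Primes denote values at this point, and we set $\tau'=(\rho'/\mu')^{1/2}$. By Step 1, we have $\Theta\leq K\rho_n^{1/10}\rho^{-1/5}$ everywhere, and $\Theta\leq K\rho_n^{1/10}$ for $t\leq T/2$. Hence $\rho'\to0$, $\tau'\to0$, and $t'>T/2$ for large $n$.

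\emph{Step 3: the limit.} Let $X'(t)$ be the track $(\xi',\rho')$. For $R\geq4$, put
\[
I=\{t\leq t_n;\ |t-t'|\leq R\tau'\},\qquad U=\{(t,X);\ t\in I,\ \cD(X,X'(t))\leq R\}.
\]
In the rest of the proof, $R$ is arbitrary but fixed, $K$ may depend on it, and $o(\cdot)$ refers to $n\to\infty$.

Let $t\in I$ and $q=\mu/\mu'$. Then $\lambda\leq K(1+q)(\lambda'+\rho+|\xi-\xi'|)$ and $\lambda'\geq\rho'$. So $\Theta\leq2\Theta'$ gives $q\leq K\big((1+q)^2\cD(X,X'(t))\big)^{1/10}$. This means that
\[
\mu\leq K\bar\mu\quad\text{in }S_{h_0},\qquad\text{where }\bar\mu=\mu'\,\cD(X,X'(t))^{1/8}.
\]
In particular $|\Delta w|\leq K\bar\mu^{3/2}\rho^{-3/2}$. We apply Lemma~\ref{lem:max} with $\omega=\bar\mu^{3/2}\rho^{1/2}$. The last term there is bounded, because $K\bar\mu\geq\rho^{1/20}$. Thus, for $t\in I$,
\begin{equation}\label{eq:growth}
|P|\leq K\bar\mu\rho,\qquad|A|\leq K\bar\mu^{1/2}\rho^{-1/2},\qquad|w|\leq K\bar\mu^{3/2}\rho^{1/2}.
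\end{equation}
It follows that $|\Db A|\leq K\tau'^{-2}$ on $U$. Averaging in time as in Step 1 gives $\tau'|A|\leq\epsilon^{-1}\int_{t-\tau'}^tN+K\epsilon$ for every $\epsilon\in(0,1)$. Using also dominated convergence, we get uniformly on $U$
\begin{equation}\label{eq:Asmall}
\tau'|A|=o(1),\qquad\int_0^\rho|A|=o(\rho'/\tau').
\end{equation}

Take any sequence of times $t\in I$, and blow up $P/(\mu'\rho')$ and $\tau'w/(\mu'\rho')$ at $X'(t)$. The limits are harmonic by \eqref{eq:basic} and \eqref{eq:Asmall}. By \eqref{eq:growth} they vanish on the boundary and grow at most like $|X|^{9/8}$ and $|X|^{11/16}$. By (L), the first is a multiple of $\ell$ and the second is zero. Therefore, uniformly on $U$,
\begin{equation}\label{eq:Plin}
\rho\,|\nabla(P/\rho)|+\rho|\nabla^2P|+\tau'|w|/\rho=o(\mu').
\end{equation}
By \eqref{eq:track} and \eqref{eq:Asmall}, we also have $\Db(P/\rho)=o(\mu'/\tau')$. Hence
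\[
P/\rho=\mu'(\gamma_n+o(1))\quad\text{on }U,\qquad\text{where }\gamma_n=P'/(\mu'\rho')\in[-1,1].
\]

\emph{Step 4: the sign.} Suppose that $c_*>0$. On the track $X'(t)$, we have
\[
\Db v_y+g=-\partial_yP+o(\mu')=\mu'(\gamma_n+o(1)),\qquad B-v_y=o(\mu'\tau'),
\]
by \eqref{eq:Asmall} and \eqref{eq:Plin}. On the other hand $\Db B+g=a\geq c_*$. We subtract and integrate over $[t'-\tau',t']$ to get $\gamma_n\geq c_*/\mu'-o(1)$. In particular $1/\mu'$ is bounded.

In the other two cases of (T), Lemma~\ref{lem:lower} gives $\gamma_n\geq0$ and $\mu'\geq\rho'^{1/40}/K$.

In all cases, $\liminf\gamma_n\geq0$ and $\rho'^{1/20}=o(\mu')$. The definition of $\mu'$ and \eqref{eq:Asmall} now force $\gamma_n\to1$. Thus $\mu/\mu'\to1$ and $P/(\mu'\rho)\to1$, uniformly on $U$.

\emph{Step 5: conclusion.} The choice of the primed point now implies that $\lambda^2/\rho\geq(1-o(1))\lambda'^2/\rho'$ on $U$. Testing this at $(t',\xi',2\rho')$ shows that $\lambda'/\rho'$ is bounded. So $\rho_n\leq K\rho'$, and $(t_n,\xi_n,\rho'/2)$ lies in $U$ for some fixed $R$. Testing at this second point gives $2(\rho_n+\rho'/2)^2\geq(1-o(1))\rho'^2$, hence $\rho_n\geq\rho'/5$ for large $n$.

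Therefore $(t_n,\xi_n,\rho_n)$ itself lies in $U$ for some fixed $R$. By \eqref{eq:Plin} and Step 4, \eqref{eq:flat} holds at this point for large $n$. This is a contradiction.
\end{proof}

\subsection{From the surface}

\begin{prop}\label{prop:flatsurf}
Assume that $\nm{\nabla\eta}_{C^\eps}\leq K$ with $0<\eps\leq1/4$, and put $\gamma=\eps/2$. Then the pressure is uniformly flat. Moreover, in a fixed strip $S_r$,
\begin{equation}\label{eq:subcrit}
\rho/K\leq P\leq K\rho,\qquad|A|\leq K\rho^{\gamma-\frac12},\qquad|\nabla^2P|\leq K\rho^{\gamma-1}.
\end{equation}
\end{prop}

\begin{proof}
Define $M(t)$ by \eqref{eq:M}, now with $\beta=\frac12+\gamma$. Interpolating with \eqref{eq:energy0} gives $|A|\leq KM^\vartheta\rho^{(\gamma-1)/2}$ for some $\vartheta<1$. By Lemma~\ref{lem:rough}, applied with the exponent $(1+\gamma)/2$,
\begin{equation}\label{eq:accel}
\nm{\nabla P}_{C^\gamma}\leq KM^{2\vartheta}.
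\end{equation}
So the accelerations of the surface particles are at most $KM^{2\vartheta}$.

Suppose that $M$ is unbounded. Choose $t_n\to T$ and $X_n$ such that $M_n=M(t_n)\to\infty$ and $\rho_n^{1-\beta}|A(t_n,X_n)|\geq M_n/2$. By \eqref{eq:energy0}, $\rho_n\to0$. Let $X_n^*$ be the surface point above $X_n$, and put
\[
v_n(Y)=\frac{v(t_n,X_n^*+\rho_nY)-v(t_n,X_n^*)}{M_n\rho_n^\beta}.
\]
The seminorms $[v_n]_{C^\beta}$ are bounded. The blow-up limit $v_\infty$ is a nonconstant, curl-free and divergence-free field on $\{\ell\geq0\}$, with $|v_\infty(Y)|\leq K|Y|^\beta$. Put
\[
\lambda_n=\min\big(M_n^{1-\vartheta}\rho_n^\eps,\ \rho_n^{\eps/2}\big),\qquad\sigma_n=\lambda_n\rho_n^{1-\beta}/M_n .
\]
Then $\lambda_n\to0$, $\rho_n^\eps=o(\lambda_n)$ and $\sigma_n^2M_n^{2\vartheta}\leq\rho_n^{1+\eps}$.

Consider the surface particle located at $X_n^*+\rho_nY$ at time $t_n$, with $Y$ bounded. At time $t_n-\sigma_n$, its position relative to the particle labelled $Y=0$ is $\rho_n\big(Y-\lambda_nv_n(Y)+O(\rho_n^\eps)\big)$. Let $\nu_n$ and $\nu_n'$ be the normals $(-\nabla\eta,1)$ at the particle $Y=0$ at the times $t_n$ and $t_n-\sigma_n$. Both surfaces are bounded in $C^{1+\eps}$, so
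\[
\nu_n\cdot Y=O(\rho_n^\eps),\qquad\nu_n'\cdot\big(Y-\lambda_nv_n(Y)\big)=O(\rho_n^\eps).
\]
Hence $\nu_n'\cdot v_n(Y)=\lambda_n^{-1}(\nu_n'-\nu_n)\cdot Y+o(1)$. The vectors $\lambda_n^{-1}(\nu_n'-\nu_n)$ are horizontal, and the horizontal part of $Y$ is arbitrary, so these vectors are bounded. Thus the normal component of $v_\infty$ is linear on $\{\ell=0\}$. It grows sublinearly, so it vanishes. By reflection $v_\infty$ extends to an entire harmonic field of sublinear growth, which must be constant. This contradiction shows that $M$ is bounded.

Lemma~\ref{lem:rough} now bounds $v$ and $P$, and gives $|\nabla^2P|\leq K\rho^{\gamma-1}$ and $|w|\leq K\rho^{1/2+\gamma}$. By \eqref{eq:accel},
\[
\nabla P=a\nabla\rho+O(\rho^\gamma),\qquad P=a\rho+O(\rho^{1+\gamma}).
\]
We have $a\geq1/K$, either by assumption or by Lemma~\ref{lem:lower} with $\kappa<\gamma$. So \eqref{eq:subcrit} holds, and the left side of the second inequality in \eqref{eq:flat} is $O(\rho^\gamma)$.
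\end{proof}

\section{Estimates of the control quantities}\label{sec:control}

In this section and the next, we assume (H) and that the pressure is uniformly flat. Fix $\theta$, an integer $j\geq2$, and $m$ such that
\[
\frac{d+1}2<\theta<\min\Big(s-\frac12,\ \frac{d+1}2+\frac14\Big),\qquad j-1<\theta<j,\qquad m=2(j-\theta)+1\in(1,3).
\]
Let $\delta>0$ be small, depending only on $d$, $L$ and $\theta$. The constants $C$ below do not depend on $\delta$. Choose $r_0\leq\min(\delta,h_0/4)$ so that \eqref{eq:flat} holds in $S_{4r_0}$, and put $S=S_{2r_0}$.

In $S\setminus S_r$, the functions $P$, $1/P$, $A$, $u$ and their spatial derivatives are bounded by $K_r$. In $S$, the quantity $|\nabla P|$ is comparable to $P/\rho$, and $\tau\leq\rho^{1/4}$. On a vertical line,
\begin{equation}\label{eq:slow}
\Big(\frac\rho R\Big)^{\delta}\leq\frac{P(R)/R}{P(\rho)/\rho}\leq\Big(\frac R\rho\Big)^{\delta}\quad\text{for }\rho\leq R,\qquad\text{so that}\qquad\frac{\rho^\delta}K\leq\frac P\rho\leq K\rho^{-\delta}.
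\end{equation}
We define scaled derivatives and a second control quantity:
\[
\sfp_i=\frac{\rho^i|\nabla^iP|}P\ \ (i\geq2),\qquad\alpha_i=\tau\rho^i|\nabla^iA|\ \ (i\geq0),\qquad\sfu_i=\rho^i|\nabla^iu|\ \ (i\geq1),
\]
\[
\cB(t)=1+\sup_S\tau|\nabla^2P| .
\]
Since $\alpha_0^2\leq C\sfp_2$, interior estimates give
\begin{equation}\label{eq:amp}
\sfp_i\leq C\delta,\qquad\alpha_i\leq C\sqrt\delta,\qquad\sfp_i\leq K\tau\cB,\qquad\alpha_i\leq K\tau N .
\end{equation}
By \eqref{eq:basic}, the function $u$ solves
\begin{equation}\label{eq:u}
P\Delta u+2\nabla P\cdot\nabla u=G:=4A:\nabla^2P+2\tr A^3+u|A|^2 .
\end{equation}

\begin{lem}\label{lem:u}
Let $0\leq\gamma_1\leq\gamma_2\leq\gamma_1+\frac14$ and $M_1,M_2\geq1$. If $|A|\leq M_1\rho^{-\gamma_1}$ and $\sfp_2+\alpha_0\leq M_2\rho^{\gamma_2}$ in $S$, then $\sfu_i\leq KM_1M_2\rho^{\gamma_2-\gamma_1}$ in $S$ for each $i\geq1$.
\end{lem}

\begin{proof}
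Put $\gamma=\gamma_2-\gamma_1$. Since $\tau|u|\leq1$, we have $\tau^2|G|\leq C|A|(\sfp_2+\alpha_0)\leq CM_1M_2\rho^\gamma$. The quantity $J=\sup_S\rho^{1-\gamma}|\nabla u|$ is finite by Lemma~\ref{lem:qual}.

Suppose that $J/(M_1M_2)\to\infty$ along a sequence of times $t_n$. Choose $X_n$ where $\rho^{1-\gamma}|\nabla u|\geq J/2$. Then $\rho_n\to0$. Blow up $(u-u(X_n))/(J\rho_n^\gamma)$ at $X_n$. By \eqref{eq:flat}, the coefficient $\nabla\log P$ becomes $\nabla\ell/\ell$ in the limit. Interior estimates give convergence in $C^1_{\rm loc}$ to a nonconstant function $u_\infty$ with
\[
\ell\Delta u_\infty+2\nabla\ell\cdot\nabla u_\infty=0,\qquad|\nabla u_\infty|\leq\ell^{\gamma-1}.
\]
So $\ell u_\infty$ is harmonic, vanishes on the boundary, and is $o(|X|^2)$. By (L), $u_\infty$ is constant, a contradiction. This proves the case $i=1$. The other cases follow from interior estimates for $u-u(X)$ on $B_X$.
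\end{proof}

For a function $F$ of time, we write $\bar F(t,\sigma)=\sigma^{-1}\int_{t-\sigma}^tF$. Put $\sfH=\nabla^2P/P$ and $\sfY=(\nabla\log P\cdot\nabla)A$. We have
\[
D_t\nabla^2P=\nabla^2(uP)-(\nabla P\cdot\nabla)A-A\nabla^2P-\nabla^2P\,A .
\]
The undifferentiated $u$ cancels when we divide by $P$, and we obtain
\begin{equation}\label{eq:H}
|D_t\sfH+\sfY|\leq C\rho^{-2}\big(\sfu_1+\sfu_2+|A|\sfp_2\big).
\end{equation}

\begin{prop}\label{prop:ctrlvel}
We have $\sfu_i\leq KN$ and $\nm u_{L^\infty(S)}\leq KN\log(N+\cB)$. Moreover, at every point of $S$ with $\tau\leq T/2\leq t$,
\[
\tau|\nabla^2P|\leq K\bar N(t,\tau).
\]
\end{prop}

\begin{proof}
We apply Lemma~\ref{lem:u} with $\gamma_1=0$, first with $\gamma_2=0$ and then with $\gamma_2=1/4$. By \eqref{eq:amp}, this gives $\sfu_i\leq KN\min\big(1,(N+\cB)\rho^{1/4}\big)$. Vertical integration gives the bound on $u$.

By \eqref{eq:amp} and \eqref{eq:slow}, $\int_0^\rho|A|\leq C\min(N\rho,\rho/\tau)$. Hence $|\Db P|\leq CP/\tau$, that is, $|\Db\tau|\leq C$. So $\tau$ and $P$ vary by at most a factor $2$ on the track during the time interval $[t-\tau/C,t]$. By \eqref{eq:basic}, \eqref{eq:track} and \eqref{eq:H},
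\[
|A|\leq N,\qquad|\Db A+P\sfH|\leq KN/\tau,\qquad|\Db\sfH|\leq KN/\rho^2 .
\]
Lemma~\ref{lem:landau}, with $f=A$, $z=\sfH$ and $k=P$, gives $|\nabla^2P|\leq K\tau^{-2}\int_{t-\tau}^tN$.
\end{proof}

\begin{prop}\label{prop:ctrlsurf}
Assume that \eqref{eq:subcrit} holds in $S$ with $0<\gamma\leq1/8$, and that $Z=\nm{\nabla\eta}_{C^{1/2}}$ is integrable on $(0,T)$. Then
\[
F=1+Z+\sup_{S_{3h_0}}\rho^\gamma|A|
\]
is integrable on $(0,T)$. Moreover $\cB\leq KF$ and $\nm u_{L^\infty(S)}\leq KN$. Finally, for $\sigma$ small, $t\geq T/2$ and $\rho\leq\sigma^2$,
\begin{equation}\label{eq:Aavg}
|A|\leq K_\sigma+K\int_{\sqrt\rho}^\sigma\bar F(t,\sigma')\frac{\dd\sigma'}{\sigma'} .
\end{equation}
\end{prop}

\begin{proof}
Here $\tau$ is comparable to $\sqrt\rho$, and $\sfp_i+\alpha_i\leq K\rho^\gamma$. Lemma~\ref{lem:u} gives both $\sfu_i\leq KF$ and $\sfu_1\leq KN\rho^\gamma$. The latter implies $|u|\leq KN$.

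Let $r=r_0(1+Z)^{-2}$. After a dilation by $1/r$, the surface is bounded in $C^{3/2}$ and $P/r$ is bounded in a strip of width one. So \eqref{eq:schauder} with exponent $1/2$ gives
\[
\rho^{1/2}|\nabla^2P|\leq K\big(r^{-1/2}+\sup\rho^{1/2}|A|^2\big)\leq KF
\]
for $\rho\leq r/2$. For $\rho\geq r/2$ the same bound follows from $|\nabla^2P|\leq K/\rho$. Thus $\cB\leq KF$.

We now use \eqref{eq:H}, \eqref{eq:track}, the bound $\int_0^\rho|A|\leq KF\rho^{1-\gamma}$, and the identities
\[
D_t\nabla A=-\nabla^3P+O(|A||\nabla A|),\qquad D_t\nabla\log P=\nabla u-A\nabla\log P .
\]
They give
\[
|\sfH|\leq KF\rho^{-3/2},\qquad|\Db\sfH+\sfY|\leq KF\rho^{-2},\qquad|\Db\sfY|\leq KF\rho^{-5/2}.
\]
Lemma~\ref{lem:landau} on $[t-\sqrt\rho,t]$, with $f=\sfH$, $z=\sfY$ and $k=1$, yields $\rho^2|\sfY|\leq K\bar F(t,\sqrt\rho)$. Along an integral curve of $\nabla P/|\nabla P|$, the depth increases at a rate comparable to one, and the derivative of $A$ is at most $K\rho|\sfY|$. Integrating up to depth $\sigma^2$ proves \eqref{eq:Aavg}.

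In particular, for $t\geq T/2$,
\[
F(t)\leq K_\sigma+Z(t)+K\int_0^\sigma\sigma'^{2\gamma}\bar F(t,\sigma')\frac{\dd\sigma'}{\sigma'} .
\]
Hence $\int_0^tF\leq K_\sigma+K\sigma^{2\gamma}\int_0^tF$ for all $t<T$. Taking $\sigma$ small shows that $F$ is integrable.
\end{proof}

\section{Energy estimates}\label{sec:energy}

\subsection{Weighted norms}

For $x_0\in\R^d$, let $\chi=e^{-\langle x-x_0\rangle}$ and
\begin{equation}\label{eq:norm}
\nm f^2=\int_S|f|^2P^{m+2}\rho^{-2j-4}\chi\dd X=\int_S|f|^2\Big(\frac P\rho\Big)^{m+2}\rho^{-2\theta-1}\chi\dd X .
\end{equation}
All estimates are uniform in $x_0$. Thanks to $\chi$, the region $S\setminus S_{r_0}$ contributes at most $K$ to each norm below.

In $S_{r_0}$, we define
\[
b=\sfp_{j+2}+\alpha_j+\alpha_{j+1}+\alpha_{j+2},\qquad\tilde u=\sfu_j .
\]
In $S\setminus S_{r_0}$, we let $b$ be the sum of all the $\sfp_i$ and $\alpha_i$ with $i\leq j+2$, and $\tilde u$ the sum of the $\sfu_i$ with $i\leq j$. Since $A$ is harmonic, $\nm b\leq C(\nm{\sfp_{j+2}}+\nm{\alpha_j})+K$. Put
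\[
\cE(t)=3+\sup_{x_0}\nm{b}^2 .
\]

For $\lambda>0$ we define, on each vertical line,
\begin{equation}\label{eq:I}
I_\lambda f(\rho)=f(\rho)+\int_\rho^{2r_0}\Big(\frac\rho R\Big)^\lambda f(R)\frac{\dd R}R .
\end{equation}
Apply Taylor's formula along a vertical line, after multiplying by a cutoff equal to $1$ for $\rho\leq r_0$ and to $0$ near $2r_0$. Together with \eqref{eq:slow}, it gives
\begin{equation}\label{eq:taylor}
\sfp_i\leq CI_{i-1-\delta}\,b,\qquad\alpha_i\leq CI_{i+\frac12-\delta}\,b\quad(i\leq j+2),\qquad\sfu_l\leq CI_l\,\tilde u\quad(l\leq j).
\end{equation}
Accordingly, we say that $\sfp_i$ has \emph{order} $i-1$ and that $\alpha_i$ has order $i+\frac12$.

On compact time intervals $P$ is comparable to $\rho$ in $S$. So Lemmas~\ref{lem:qual} and~\ref{lem:finite}, applied to $P+gy$, $A$ and $u$, show that $\cE$ and $\nm{\sfu_{j+1}}$ are bounded there. So is $\nm{\sfu_j}$, by vertical integration and \eqref{eq:hardy}.

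\begin{lem}\label{lem:prod}
Let $\mathcal P$ be a product of two or three factors among $\sfp_2,\dots,\sfp_{j+2},\alpha_0,\dots,\alpha_{j+2}$, of total order at least $j+1$. Then
\[
\nm{\mathcal P/\tau}\leq K(N+\cB)\nm b .
\]
If $i\geq2$, $l\geq1$ and $i+l=j+2$, then
\[
\nm{\sfp_i\sfu_l}\leq C\sqrt\delta\nm{\sfu_j}+KN(1+\nm b).
\]
\end{lem}

\begin{proof}
We use \eqref{eq:taylor} and Lemma~\ref{lem:hardy}. If one factor is $\alpha_0$, we bound it by $N\tau$ and merge the others by \eqref{eq:para}. Otherwise all orders are at least $1$. We then reduce to two factors by \eqref{eq:para}, and apply \eqref{eq:para2} with $b\leq K(N+\cB)\tau$. In both cases $\mathcal P/\tau\leq K(N+\cB)I_{j+1/4}\,b$, and \eqref{eq:hardy} applies. The second estimate follows from \eqref{eq:para} and \eqref{eq:hardy}, since $b\leq C\sqrt\delta$ and $\tilde u\leq KN$.
\end{proof}

\subsection{The material derivative of the pressure}

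\begin{lem}\label{lem:scalar}
Let $k\geq2$. Let $f$ be $C^2$ in $S$, with $|f|+|\nabla f|\leq K$ in $S\setminus S_{r_0}$, and suppose that the left side below is finite. Then
\[
\nm{\rho^jf}+\nm{\rho^{j+1}\nabla f}\leq C\nm{\rho^{j+2}\big(\Delta f+k\nabla\log P\cdot\nabla f\big)}+K .
\]
\end{lem}

\begin{proof}
Let $\bn=\nabla\log P$ and $\omega=P^m(P/\rho)^2\chi$, so that $\nm{\rho^{j+1}f}^2=\int\omega f^2$. By \eqref{eq:flat} and $r_0\leq\delta$,
\[
\nabla\log\omega=m\bn+O(\delta/\rho),\qquad\dive(\omega\bn)=\omega\big((m-1)|\bn|^2+O(\delta/\rho^2)\big).
\]
Put $J_0=\int\omega|\bn|^2f^2$, $J_1=\int\omega|\nabla f|^2$ and $J=\int\omega f\,\bn\cdot\nabla f$.

We integrate by parts with two cutoffs. The one near $\rho=2r_0$ costs $K$. The one in the region $\rho\sim\epsilon$ costs $o(1)$ as $\epsilon\to0$, because $J_0$ and $J_1$ are finite. Up to errors bounded by $C\delta(J_0+J_1)+K$, we find
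\[
2J=-(m-1)J_0,\qquad-\int\omega f(\Delta f+k\,\bn\cdot\nabla f)=J_1+(m-k)J .
\]
Since $J^2\leq J_0J_1$, the first relation gives $(m-1)^2J_0\leq4J_1$, up to the same errors. The right side of the second relation is therefore at least
\[
J_1-\frac{(m-2)_+(m-1)}2J_0\geq\Big(1-\frac{2(m-2)_+}{m-1}\Big)J_1 .
\]
The last bracket is positive because $1<m<3$. We conclude by the Cauchy--Schwarz inequality, for $\delta$ small.
\end{proof}

\begin{prop}\label{prop:w}
We have
\[
\nm{\rho^{j+2}\nabla^{j+2}w/P}\leq K\big(N+\cB+\nm u_{L^\infty(S)}\big)(1+\nm b).
\]
\end{prop}

\begin{proof}
Let $U=\nabla^ju$. Differentiating \eqref{eq:u} $j$ times gives
\begin{equation}\label{eq:U}
\big|P\Delta U+2\nabla P\cdot\nabla U+j\,\mathrm{Sym}(\nabla P\otimes\nabla^{j-1}\Delta u)\big|\leq CP\rho^{-j-2}\cR,
\end{equation}
where $\mathrm{Sym}$ is the symmetrization and
\[
\cR=\sum_{i=2}^{j+1}\sfp_i\sfu_{j+2-i}+\frac1\tau\sum_{i=0}^j\big(\alpha_i\sfp_{j+2-i}+\alpha_i\alpha_{j-i}\big)+\frac1\tau\sum_{i_1+i_2+i_3=j}\alpha_{i_1}\alpha_{i_2}\alpha_{i_3}.
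\]
To differentiate $u|A|^2$, we used $|u|\leq1/\tau$ when no derivative falls on $u$, and $|A|^2=-\Delta P$ otherwise. By Lemma~\ref{lem:prod},
\begin{equation}\label{eq:R}
\nm\cR\leq C\sqrt\delta\nm{\sfu_j}+K(N+\cB)(1+\nm b).
\end{equation}

Let $\nu=\nabla P/|\nabla P|$. Write $U=U_0+\dots+U_j$, where $U_l$ is the orthogonal projection of $U$ on the symmetric tensors with exactly $l$ indices along $\nu$. These projections are smooth functions of $\nu$, and $\rho|\nabla\nu|+\rho^2|\nabla^2\nu|\leq C\delta$.

At a given point, complete $\nu$ into an orthonormal basis $(\nu,e_1,\dots,e_d)$ and freeze this basis. Consider the third term of \eqref{eq:U}. Its component with $l$ indices $\nu$ and with a multi-index $\beta$ in the directions $e_i$ is
\[
l\,|\nabla P|\,\partial_\nu^{l-1}\partial_e^\beta\Delta u=l\,|\nabla P|\Big(\partial_\nu\big(\partial_\nu^l\partial_e^\beta u\big)+\sum_i\partial_{e_i}\big(\partial_\nu^{l-1}\partial_{e_i}\partial_e^\beta u\big)\Big).
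\]
The system is therefore triangular. With $U_{-1}=0$,
\[
\big|\Delta U_l+(2+l)\nabla\log P\cdot\nabla U_l\big|\leq C\rho^{-1}|\nabla U_{l-1}|+C\rho^{-j-2}\big(\cR+\delta\sfu_j+\delta\sfu_{j+1}\big).
\]
We apply Lemma~\ref{lem:scalar} to the Cartesian components of $U_0,\dots,U_j$ in turn, and obtain
\[
\nm{\sfu_j}+\nm{\sfu_{j+1}}\leq C\nm\cR+C\delta\big(\nm{\sfu_j}+\nm{\sfu_{j+1}}\big)+K .
\]
By \eqref{eq:R}, for $\delta$ small, both $\nm{\sfu_j}+\nm{\sfu_{j+1}}$ and $\nm\cR$ are at most $K(N+\cB)(1+\nm b)$. The same holds for $\nm{\sfu_{j+2}}$, by the interior $H^2$ estimate, since $\rho^{j+2}|\Delta U|\leq C(\sfu_{j+1}+\cR)$. Finally $w=uP$, so that
\[
\rho^{j+2}|\nabla^{j+2}w|/P\leq C\big(|u|\sfp_{j+2}+\sfu_{j+2}+\sfu_{j+1}+\cR\big).\qedhere
\]
\end{proof}

\subsection{The energy inequality}

\begin{prop}\label{prop:energy}
For $0\leq t_0\leq t<T$,
\[
\cE(t)\leq K\cE(t_0)\exp\Big(K\int_{t_0}^t\big(N+\cB+\nm u_{L^\infty(S)}\big)\dd t'\Big).
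\]
\end{prop}

\begin{proof}
Let $Q=\nabla^{j+2}P$ and $\Phi=\nabla^{j+2}\phi=\nabla^jA$. Let $W\in C^\infty(0,\infty)$ be equal to $p^{m+1}/(m+1)$ for small $p$, and to $0$ for $p\geq r_0^{3/2}/2$. Then $W(P)$ vanishes in $S\setminus S_{r_0}$. Define
\[
E=\int_S\Big(W'(P)|Q|^2+\frac12W''(P)|\nabla P|^2|\Phi|^2\Big)\chi\dd X .
\]
The region where $W(P)$ differs from the pure power lies at a depth bounded from below. Hence $E+K$ is comparable to $1+\nm b^2$ for a suitable $K$.

To justify the computation, we first multiply $W(p)$ by a function of $p/\epsilon$ that vanishes near $0$ and equals $1$ on $[1,\infty)$. We will only use that $|W^{(i)}(p)|\leq Kp^{m+1-i}$ for $i\leq3$, which holds uniformly in $\epsilon$. The time-integrated inequality then passes to the limit $\epsilon\to0$ by dominated convergence.

Differentiating $D_tP=w$ and $D_tv=-\nabla P-ge_y$ gives
\[
D_tQ=-\nabla P\cdot\nabla\Phi+R_1,\qquad D_t\Phi=-Q+R_2,
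\]
where
\[
\frac{\rho^{j+2}|R_1|}P\leq\frac{\rho^{j+2}|\nabla^{j+2}w|}P+\frac C\tau\sum_{i=0}^j\alpha_i\sfp_{j+2-i},\qquad\tau\rho^j|R_2|\leq\frac C\tau\sum_{i=0}^j\alpha_i\alpha_{j-i}.
\]
Since $\dive v=0$, we obtain $\mathrm dE/\mathrm dt$ by applying $D_t$ to the integrand. Call a term \emph{admissible} if it is bounded by $K(N+\cB+\nm u_{L^\infty(S)})(1+\nm b^2)$. The contributions of $R_1$ and $R_2$ are admissible, by Lemma~\ref{lem:prod} and Proposition~\ref{prop:w}. So are the terms where $D_t$ falls on a weight, because
\[
D_tP=uP,\qquad|D_t\nabla P|=|\nabla w-A\nabla P|\leq K(|u|+N)|\nabla P|,\qquad|D_t\chi|\leq K\chi .
\]
There remains
\[
\mathcal M=-2\int W'\chi\,Q\cdot(\nabla P\cdot\nabla\Phi)-\int W''|\nabla P|^2\chi\,Q\cdot\Phi .
\]
We use Green's identity $\int W\chi\,\Phi\cdot\Delta Q=\int Q\cdot\Delta(W\chi\Phi)$. Since $\Delta\Phi=0$, it gives
\begin{align*}
\mathcal M={}&-\int W\chi\,\Phi\cdot\Delta Q+\int W'\chi\,\Delta P\;Q\cdot\Phi\\
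&+\int(2W'\nabla P\cdot\nabla\chi+W\Delta\chi)\,Q\cdot\Phi+2\int W\,Q\cdot(\nabla\chi\cdot\nabla\Phi).
\end{align*}
Recall that $\Delta P=-|A|^2$ and $\Delta Q=-\nabla^{j+2}|A|^2$. Up to a factor $K$ and the weight in \eqref{eq:norm}, the two integrands on the first line are bounded by
\[
\alpha_j\sum_{i=0}^{j+2}\frac{\alpha_i\alpha_{j+2-i}}\tau\qquad\text{and}\qquad\frac{\alpha_0^2}\tau\,\sfp_{j+2}\,\alpha_j\leq Nb^2 .
\]
Those on the second line are bounded in the same way by $(\rho/\tau)b^2=\sqrt P\,b^2\leq Kb^2$. By Lemma~\ref{lem:prod}, $\mathcal M$ is admissible. We conclude by Gr\"onwall's lemma, and take the supremum over $x_0$.
\end{proof}

\begin{prop}\label{prop:embed}
There is $\gamma_0\in(0,\frac12)$ such that, in $S$,
\[
(\tau+\rho^{1/2})|\nabla^2P|+\rho|\nabla A|\leq K\rho^{\gamma_0}\cE^{1/2}.
\]
In particular $N+\cB\leq K\cE^{1/2}$.
\end{prop}

\begin{proof}
Write $\theta-\frac d2=\frac12+4\gamma_0$, so that $0<\gamma_0<1/16$. Let $X\in S_{r_0}$, and take $x_0=x$. By \eqref{eq:norm} and \eqref{eq:slow}, the quadratic mean of $\sfp_{j+2}+\alpha_j$ on $B_X$ is at most $K\rho^{\theta-d/2-3\delta}\cE^{1/2}$. By \eqref{eq:amp}, the scaled derivatives of all orders are bounded on $B_X$. Interpolation between $L^2$ and a high $C^i$ norm on this ball gives
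\[
b\leq K\big(\rho^{\theta-d/2-3\delta}\cE^{1/2}\big)^{1-\delta}\leq K\rho^{\frac12+3\gamma_0}\cE^{1/2}
\]
for $\delta$ small. By \eqref{eq:taylor}, the same bound holds for $\sfp_2$ and $\alpha_1$, whose orders are at least $1$. The proposition follows from \eqref{eq:slow}.
\end{proof}

\section{Proof of the main results}\label{sec:proof}

Both theorems reduce to the following statement. Put $\Lambda(t)=\sup_{t'\leq t}\cE(t')$.

\begin{prop}\label{prop:close}
Assume (H) and that the pressure is uniformly flat. Then there is no pair of a nonnegative function $F\in L^1(0,T)$ and a constant $K$ such that, for every small $\sigma>0$ and all $t\in[T/2,T)$,
\begin{equation}\label{eq:close}
N+\cB+\nm u_{L^\infty(S)}\leq K_\sigma+KF\log\Lambda+K\int_{\sigma\Lambda^{-K}}^\sigma\bar F(t,\sigma')\frac{\dd\sigma'}{\sigma'} .
\end{equation}
\end{prop}

\begin{proof}
Suppose that \eqref{eq:close} holds. For $\sigma'\leq\sigma$, we have $\int_{T-\sigma}^T\bar F(t,\sigma')\dd t\leq\int_{T-2\sigma}^TF$. Since $\Lambda$ is nondecreasing, Proposition~\ref{prop:energy} with $t_0=T-\sigma$ gives
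\[
\log\Lambda(t)\leq K_\sigma+K\log\Lambda(t)\int_{T-2\sigma}^TF ,
\]
where $K$ does not depend on $\sigma$. Taking $\sigma$ small shows that $\cE$ is bounded on $[0,T)$.

By Proposition~\ref{prop:embed}, $\nabla P$ is bounded in $C^{1/2}(S)$ and $A$ is bounded in $C^{\gamma_0}(S)$. By Proposition~\ref{prop:ctrlvel}, $\nabla w=u\nabla P+P\nabla u$ is bounded, and so is $D_t\nabla P=\nabla w-A\nabla P$. By \eqref{eq:slow}, for every $\rho<2r_0$,
\[
a\geq P/\rho-K\rho^{1/2}\geq\rho^\delta/K-K\rho^{1/2}.
\]
Hence $a\geq1/K$. On $\Sigma$ we have
\[
\nabla\eta=\nabla_xP/a,\qquad\partial_i(V,B)=A(e_i+\partial_i\eta\,e_y),\qquad\partial_ta+V\cdot\nabla a=-D_t\partial_yP .
\]
So all the functions listed in Theorem~\ref{thm:dP} are bounded on $[0,T)$, with $\eps=\gamma_0$. This contradicts $T<\infty$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:vel}]
Suppose that $T<\infty$ and that $N_0=\nm{\nabla(V,B)}_{L^\infty}$ is integrable. If the bottom is general, suppose also that $1/h$ and $1/c$ are bounded.

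We first check (H). By \eqref{eq:surf} and Gr\"onwall's lemma, $\nabla\eta$ is bounded, and $|\Db\nabla\eta|\leq KN_0$. The flow of $V$ is uniformly bi-Lipschitz. So for $t\geq t_0$,
\[
|\nabla\eta(t,x)-\nabla\eta(t,x')|\leq K\int_{t_0}^TN_0+K_{t_0}|x-x'|^{1/2}.
\]
This gives a modulus of continuity independent of $t$.

On $\Sigma$, the matrix $A$ is symmetric and trace-free, so it is determined by its action on tangent vectors. Hence $|A|\leq CN_0$ on $\Sigma$. If the bottom is the plane $\{y=-H\}$, reflection and the maximum principle give $|A|\leq CN_0$ in the whole fluid. Then $|\Db(\eta+H)|=|B|\leq CN_0(\eta+H)$, and $1/h$ is bounded in this case too.

Thus (H) and (T) hold. The maximum principle in $S_{3h_0}$ and \eqref{eq:energy0} give $N\leq K(1+N_0)$. By Proposition~\ref{prop:flatvel}, the pressure is uniformly flat.

We now verify \eqref{eq:close} with $F=N$. Propositions~\ref{prop:ctrlvel} and~\ref{prop:embed} give $\nm u_{L^\infty(S)}\leq KN\log\Lambda$. To bound $\tau|\nabla^2P|$, we distinguish three cases.
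\begin{itemize}
\item If $\tau\geq\sigma/2$, then $\tau|\nabla^2P|=\sfp_2/\tau\leq2/\sigma$.
\item If $\tau\leq\sigma\Lambda^{-1/\gamma_0}$, then $\tau|\nabla^2P|\leq K$ by Proposition~\ref{prop:embed}, since $\rho=\tau\sqrt P\leq K\tau$.
\item Otherwise, Proposition~\ref{prop:ctrlvel} gives $\tau|\nabla^2P|\leq K\bar N(t,\tau)\leq K\int_\tau^{2\tau}\bar N(t,\sigma')\dd\sigma'/\sigma'$.
\end{itemize}
So \eqref{eq:close} holds, which contradicts Proposition~\ref{prop:close}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:surf}]
We may assume that $\eps\leq1/4$. Suppose that $T<\infty$ and that the listed quantities are finite. Then (H) and (T) hold, so Propositions~\ref{prop:flatsurf} and~\ref{prop:ctrlsurf} apply. Let $F$ be the integrable function given by the latter. Then $\cB\leq KF$ and $\nm u_{L^\infty(S)}\leq KN$.

It remains to bound $N$. Let $\rho_1=\sigma^2\Lambda^{-1/\gamma_0}$. For $\rho\geq\sigma^2$ we use \eqref{eq:energy0}, and for $\rho_1\leq\rho\leq\sigma^2$ we use \eqref{eq:Aavg}. By Proposition~\ref{prop:embed}, $A$ varies by at most $K$ on the vertical segments $\{\rho\leq\rho_1\}$. So \eqref{eq:close} holds, which contradicts Proposition~\ref{prop:close}.
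\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:curv}]
Suppose that the slope and $\nm\varkappa_{L^p}$ are bounded. Each $\partial_i\eta$ solves a uniformly elliptic equation in divergence form with right side $\partial_i\varkappa$. Since $p>d$, it is uniformly H\"older continuous \cite[Theorem 8.24]{GT}. The mean curvature equation then has uniformly continuous coefficients. By \cite[Chapter 9]{GT}, $\eta$ is bounded in $W^{2,2d}$ on unit balls, up to additive constants. So $\nabla\eta$ is bounded in $C^{1/2}$, and Theorem~\ref{thm:surf} gives $T=\infty$.
\end{proof}

\appendix
\section{Interpolation and weighted inequalities}\label{app}

The first lemma is an inequality of Landau--Kolmogorov type.

\begin{lem}\label{lem:landau}
Let $I$ be an interval of length $\sigma$, let $f$ and $z$ be vector-valued $C^1$ functions on $I$, and let $k$ be a scalar function with $0<k_0\leq k\leq4k_0$. Then
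\[
k_0\sup_I|z|\leq C\int_I\big(\sigma^{-2}|f|+\sigma^{-1}|f'+kz|+k_0|z'|\big).
\]
\end{lem}

\begin{proof}
Choose $t_1$ and $t_2$ in the first and last thirds of $I$, with $|f(t_i)|\leq3\sigma^{-1}\int_I|f|$. Then use, for $t\in I$,
\[
z(t)\int_{t_1}^{t_2}k=f(t_1)-f(t_2)+\int_{t_1}^{t_2}(f'+kz)+\int_{t_1}^{t_2}k\,(z(t)-z).\qedhere
\]
\end{proof}

The second lemma takes the place of the paraproduct estimates. It uses the notation \eqref{eq:norm} and \eqref{eq:I}.

\begin{lem}\label{lem:hardy}
Let $f,f'\geq0$ be functions on $S$, and let $\delta$ be small. If $\lambda\geq j$, then
\begin{equation}\label{eq:hardy}
\nm{I_\lambda f}\leq C\nm f .
\end{equation}
If $\lambda,\lambda'\geq1/4$, then
\begin{equation}\label{eq:para}
I_\lambda f\;I_{\lambda'}f'\leq C\nm{f'}_{L^\infty}I_{\lambda+\lambda'}f+C\nm f_{L^\infty}I_{\lambda+\lambda'}f' .
\end{equation}
If $\lambda,\lambda'\geq3/4$ and $f\leq M\tau$, then
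\begin{equation}\label{eq:para2}
\tau^{-1}\,I_\lambda f\;I_{\lambda'}f\leq CM\,I_{\lambda+\lambda'-\frac12-\delta}\,f .
\end{equation}
\end{lem}

\begin{proof}
On a vertical line, consider the density of the weight in \eqref{eq:norm} with respect to $\mathrm d\rho/\rho$. By \eqref{eq:slow}, its value at $\rho$ is at most $(R/\rho)^{2\theta+5\delta}$ times its value at $R\geq\rho$. Since $j>\theta+3\delta$, Young's inequality on the multiplicative group gives \eqref{eq:hardy}.

Write $I_\lambda f=\int(\rho/R)^\lambda f(R)\dd\pi(R)$, where $\pi$ is the sum of $\mathrm dR/R$ on $(\rho,2r_0)$ and of the Dirac mass at $\rho$. The product in \eqref{eq:para} is a double integral in $(R,R')$. On the part where $R\leq R'$, we bound $f'(R')$ by its supremum and use
\[
\int_{R'\geq R}(\rho/R')^{\lambda'}\dd\pi(R')\leq C(\rho/R)^{\lambda'}.
\]
The other part is symmetric. For \eqref{eq:para2} we argue in the same way, with the bound $f(R')\leq M\tau(\rho)(R'/\rho)^{\frac12+\delta}$, which follows from \eqref{eq:slow}.
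\end{proof}

\begin{lem}\label{lem:finite}
Let $f\in H^\sigma(S_{2r})$ satisfy $|\nabla^lf|\leq K_l\rho^{-l}$ for all $l$. If $i$ is an integer and $0<\sigma'<\min(\sigma,i)$, then
\[
\int_{S_r}\rho^{2(i-\sigma')}|\nabla^if|^2\chi\dd X
\]
is bounded in terms of $\nm f_{H^\sigma}$ and finitely many of the $K_l$.
\end{lem}

\begin{proof}
We may assume that $\sigma<i$. Cover the layer $\{R/2\leq\rho\leq R\}$ by balls $B_X$ with bounded overlap. On each ball, subtract a polynomial of degree less than $\sigma$ and interpolate between $H^\sigma$ and $H^l$, with $l$ large. After summation, the $L^2(\chi\dd X)$ norm of $\nabla^if$ on the layer is $O\big(R^{-(i-\sigma)l/(l-\sigma)}\big)$. We choose $l$ so that $(i-\sigma)l/(l-\sigma)<i-\sigma'$, and sum over dyadic $R$.
\end{proof}

\end{document}
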